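\documentclass[10pt]{amsart}

\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\renewcommand{\mod}{\opname{mod}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\PHom}{\opname{PHom}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\End}{\opname{End}}
\newcommand{\Gr}{\opname{Gr}}
\newcommand{\GL}{\opname{GL}}
\newcommand{\Mat}{\opname{Mat}}
\newcommand{\rep}{\opname{rep}}
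\newcommand{\ext}{\operatorname{ext}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dimv}{\operatorname{\underline{dim}}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\Mst}{\mathcal M^{\rm st}}
\newcommand{\Mss}{\mathcal M^{\rm ss}}

\begin{document}

\title[Newton polytopes and the tame-wild dichotomy]{Newton polytopes and the tame-wild dichotomy in $\tau$-tilting theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a tame-wild dichotomy for the stable modules of an arbitrary finite dimensional algebra $A$ over an algebraically closed field $\kk$. Either $A$ is $E$-tame and all its moduli spaces of stable modules have dimension at most one, or the finite dimensional $\kk\langle x,y\rangle$-modules embed fully faithfully into $\mod A$, with the simple modules going to stable ones. In particular, an algebra which is not $E$-tame is strictly wild. The main tool is a stabilization theorem for Newton polytopes: the Newton polytope of a general presentation with $g$-vector $m\bg$ is $m$ times a lattice polytope, and this lattice polytope is the same for all large $m$.
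\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The $\tau$-tilting theory of Adachi, Iyama, and Reiten \cite{AIR14} carries a large part of the combinatorics of cluster algebras over to arbitrary finite dimensional algebras. Its basic objects, the $\tau$-rigid pairs, are determined by their $g$-vectors, but in general many integer vectors are not $g$-vectors of $\tau$-rigid pairs. Derksen and Fei \cite{DF15} attached to every $\bg\in\mathbb Z^n$ a \emph{general presentation}, and to every pair $(\bh,\bg)$ the generic value $\ee(\bh,\bg)$ of the $E$-invariant, a notion which originates in the categorification of cluster algebras \cite{DWZ10}. The same vectors serve as weights for King's stability \cite{Kin94}. The stable modules label the walls in the space of $g$-vectors \cite{BST19}, and they are the points of the moduli spaces of the algebra.

Drozd's theorem \cite{Dro80,CB88} divides finite dimensional algebras into two classes. Over a tame algebra the indecomposable modules come in families with at most one parameter, while the module category of a wild algebra contains that of the free algebra $\kk\langle x,y\rangle$, up to extra morphisms. This division is not the one seen by $\tau$-tilting theory: a local algebra, for example, is usually wild, and yet it has a single stable module. The aim of this paper is to prove the counterpart of Drozd's theorem in $\tau$-tilting theory, following the dictionary in Table \ref{table}.

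\begin{table}[ht!]
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
&Indecomposable modules&Stable modules\\
\hline
No infinite families&Representation-finite algebras&$E$-finite algebras\\
\hline
At most one parameter&Tame algebras&$E$-tame algebras\\
\hline
Families over $\kk\langle x,y\rangle$&Wild algebras&Stably wild algebras\\
\hline
\end{tabular}
\medskip
\caption{Representation type vs.\ $\tau$-tilting theory}\label{table}
\end{table}

From now on $\kk$ is an algebraically closed field of any characteristic, and $A$ is a finite dimensional basic $\kk$-algebra with $n$ simple modules. For any $\kk$-algebra $R$, we write $\mod R$ for the category of finite dimensional left $R$-modules. We denote by $\Mst(\bv,\bw)$ the moduli space of $\bw$-stable $A$-modules with dimension vector $\bv$.

\begin{definition}[$E$-tame, stably tame and stably wild algebras]\label{def:main}
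(i) The algebra $A$ is \emph{$E$-tame} \cite{AI24} if $\ee(\bg,\bg)=0$ for all $\bg\in\mathbb Z^n$.

(ii) The algebra $A$ is \emph{stably tame} if $\dim\Mst(\bv,\bw)\leq 1$ for all $\bv\in\mathbb N^n$ and $\bw\in\mathbb Z^n$.

(iii) The algebra $A$ is \emph{strictly wild} if there is an $A$-$\kk\langle x,y\rangle$-bimodule $W$, free of finite rank over $\kk\langle x,y\rangle$, such that $W\otimes-:\mod\kk\langle x,y\rangle\to\mod A$ is fully faithful. We call $A$ \emph{stably wild} if one can choose $W$ and a weight $\bu\in\mathbb Z^n$ so that, in addition, this functor sends every simple module to a $\bu$-stable module.
\end{definition}

Tame algebras are $E$-tame. This is deduced in \cite{GLS22,PY23} from Crawley-Boevey's work on bocses \cite{CB88}; see also \cite{AI24}. So an algebra which is not $E$-tame is wild, but the embedding given by Drozd's theorem need not produce any bricks or stable modules. Tameness conditions on bricks and on moduli spaces were studied in \cite{BD10,CC15,MP25}, and Pfeifer \cite{Pfe25} related families of stable modules over $E$-tame algebras to their $g$-vectors. The closest result to ours is due to Mousavand and Paquette \cite{MP26}, who recently established the first row of Table \ref{table}: all the spaces $\Mst(\bv,\bw)$ are finite if and only if $A$ is \emph{$E$-finite}, that is, every integer vector is the $g$-vector of a $\tau$-rigid pair. The other two rows lead to the following question.

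\begin{question}
\emph{Is every algebra either stably tame or stably wild, and does the $E$-invariant tell which?}
\end{question}

Our approach goes through Newton polytopes. The \emph{Newton polytope} $\PP(M)$ of a module $M$ has as its vertices the extreme points among the dimension vectors of the quotients of $M$. Fei \cite{Fei23b} showed that its support function computes the $E$-invariant between $M$ and a sufficiently large general presentation. Cao \cite{Cao26} used the case of $\tau$-rigid pairs, where the partial $F$-invariant and the partial $E$-invariant agree, to prove that a $\tau$-rigid module can be recovered from its Newton polytope. We study the polytope $\PP(\bg)$ of the cokernel of a general presentation with an arbitrary $g$-vector $\bg$. Outside the $\tau$-rigid case, $\PP(m\bg)$ can be strictly smaller than $m\PP(\bg)$, and the first task is to control this.

We can now state our results.

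\begin{theorem}\label{A-thm}
Exactly one of the following holds.
\begin{itemize}
\item[(i)] The algebra $A$ is $E$-tame and stably tame.
\item[(ii)] The algebra $A$ is not $E$-tame and is stably wild. In this case there are $\bv$ and $\bu$ such that $\dim\Mst(l\bv,\bu)\geq l^2+1$ for all $l\geq1$.
\end{itemize}
\end{theorem}

Thus a single two-dimensional family of stable modules forces stable wildness. Likewise, every algebra which is not strictly wild is $E$-tame.

\begin{theorem}\label{B-thm}
Let $\bg\in\mathbb Z^n$. For every $m\geq1$, the polytope $\frac1m\PP(m\bg)$ has integer vertices. For all sufficiently large $m$, it is equal to a fixed polytope $\PP_\infty(\bg)$.
\end{theorem}

Let $F_\bg[-]$ be the support function of $\PP_\infty(\bg)$, and let $F^{\rm op}_\bg[-]$ be the corresponding function for $A^{\rm op}$. For path algebras, Schofield \cite[Theorem 5.4]{Sch92} expressed the generic dimension of $\Ext^1$ both through the generic quotients of one argument and through the generic subrepresentations of the other. Fei \cite{Fei23b} pointed out that no analogue was available for two general presentations. Theorem \ref{B-thm} supplies one for large multiples.

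\begin{theorem}\label{C-thm}
Let $\bg,\bh\in\mathbb Z^n$. For all sufficiently large $l$ and $m$, we have
\[\ee(l\bh,m\bg)=lm\,F_\bg[\bh]=lm\,F^{\rm op}_{-\bh}[-\bg].\]
\end{theorem}

The proofs use neither bocses nor Drozd's theorem. The tame half of Theorem \ref{A-thm} rests on dimension counts of the kind found in \cite{Sch92,CB96} and on the projectivity of King's moduli spaces. The main work lies in the wild half, whose steps are the following.
\begin{itemize}
\item[(i)] A vertex of $\PP(m\bg)$ determines a quotient of a general presentation which is equivariant for $\GL_m$. This makes its dimension vector divisible by $m$, and Theorem \ref{B-thm} follows.
\item[(ii)] If $A$ is not $E$-tame, we obtain $\bg$ with $\PP(2\bg)=2\PP(\bg)$ and $F_\bg[\bg]>0$. Block triangular presentations then give non-split extensions by all members of an infinite family of stable modules.
\item[(iii)] Two minimality arguments turn these extensions into a pair of $\Hom$-orthogonal bricks $X,C$ with $\dim\Ext^1_A(X,C)\geq4$, such that every non-split extension of $X$ by $C$ is stable.
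\item[(iv)] This pair gives an embedding of $\mod\kk\langle x_1,x_2,x_3\rangle$. It sends a simple module to a stable one whenever a certain linear pencil is invertible on that module. A final substitution makes the pencil invertible on all modules.
\end{itemize}

\begin{remark}
Stable modules cannot be replaced by bricks in Theorem \ref{A-thm}. In Section \ref{sec:bricks} we give an $E$-tame algebra which is strictly wild, and an algebra which has a two-parameter family of bricks and is not strictly wild. We also note that our results do not decide whether every $E$-finite algebra is $\tau$-tilting finite, which is Demonet's conjecture; see \cite{MP26}.
\end{remark}

\section{Preliminaries on presentations, polytopes and stable modules}

Let $e_1,\ldots,e_n$ be a complete set of primitive orthogonal idempotents of $A$, and put $P_i=Ae_i$. We abbreviate the inner product $\langle\br,\dimv X\rangle$ to $\langle\br,X\rangle$. The dimensions of $\Hom_A$ and $\Ext^1_A$ are written $\hom$ and $\ext^1$. Both are upper semicontinuous on the varieties $\rep(A,\bv)$ of modules with dimension vector $\bv$.

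\subsection{Presentations and the $E$-invariant}
We follow \cite{DF15}, with the sign convention of \cite{Cao26}. A \emph{presentation} is a map $d:P^1\to P^0$ of finitely generated projective modules. Its \emph{$g$-vector} is $\bg_d=[P^1]-[P^0]\in\mathbb Z^n$, written in the basis $[P_1],\ldots,[P_n]$, and its cokernel is denoted by $M_d$. For $X\in\mod A$, the induced linear map
\[d_X:\Hom_A(P^0,X)\longrightarrow\Hom_A(P^1,X)\]
has kernel $\Hom_A(M_d,X)$. We write $E(d,X)$ for its cokernel and put $\ee(d,X)=\dim E(d,X)$. Then
\begin{equation}\label{eqn:euler}
\ee(d,X)-\hom(M_d,X)=\langle\bg_d,X\rangle.
\end{equation}
Let $D$ be the $\kk$-duality, $\nu$ the Nakayama functor and $K_d=\ker\nu d$. Since $D\Hom_A(P,X)\cong\Hom_A(X,\nu P)$ for projective $P$, we have
\begin{equation}\label{eqn:AR}
DE(d,X)\cong\Hom_A(X,K_d).
\end{equation}

For $\bg=(g_1,\ldots,g_n)\in\mathbb Z^n$, put
\[P^1_\bg=\bigoplus_{g_i>0}P_i^{g_i},\qquad P^0_\bg=\bigoplus_{g_i<0}P_i^{-g_i},\qquad \PHom(\bg)=\Hom_A(P^1_\bg,P^0_\bg).\]
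A property holds for a \emph{general} presentation if it holds on a non-empty open subset of $\PHom(\bg)$. We define
\[\ee(\bh,\bg)=\min\{\ee(d,M_{d'})\mid d\in\PHom(\bh),\ d'\in\PHom(\bg)\}.\]

The map $d\mapsto d^*=\Hom_A(d,A)$ identifies $\PHom(\bg)$ with the space $\PHom(-\bg)$ of $A^{\rm op}$, and $M_{d^*}=DK_d$. Since $E(d,M_{d'})$ is the space of homotopy classes of maps $d\to d'[1]$, this duality gives
\begin{equation}\label{eqn:dual}
\ee_A(\bh,\bg)=\ee_{A^{\rm op}}(-\bg,-\bh).
\end{equation}

\subsection{Newton polytopes of modules}
The Newton polytope $\PP(M)$ is the convex hull of the vectors $\dimv M/L$, where $L$ runs through the submodules of $M$. Its support function is the tropical $F$-polynomial
\[F_M[\br]=\max\{\langle\br,M/L\rangle\mid L\subseteq M\}\geq0.\]
A quotient of $M\oplus M'$ is an extension of a quotient of $M'$ by a quotient of $M$, so $\PP(M\oplus M')=\PP(M)+\PP(M')$. The functor $E(d,-)$ preserves surjections, so \eqref{eqn:euler} gives
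\begin{equation}\label{eqn:lower}
\ee(d,X)\geq F_X[\bg_d].
\end{equation}

\begin{lemma}[\cite{BKT14,Fei23a}]\label{lem:vertex}
Let $\bc$ be a vertex of $\PP(M)$. Then $M$ has a unique submodule $L$ with $\dimv M/L=\bc$, and $\Hom_A(L,M/L)=0$.
\end{lemma}
\begin{proof}
If $L$ and $L'$ are two such submodules, then $\dimv M/(L\cap L')+\dimv M/(L+L')=2\bc$. As $\bc$ is a vertex, both terms equal $\bc$, and so $L=L'$. If $f:L\to M/L$ has image with dimension vector $\bv$, then $M/\ker f$ and the cokernel of $f$ have dimension vectors $\bc+\bv$ and $\bc-\bv$. Hence $\bv=0$.
\end{proof}

\subsection{Stable modules}

\begin{definition}[Semistable and stable modules]
Let $\bw\in\mathbb Z^n$. A module $X$ is \emph{$\bw$-semistable} if $\langle\bw,X\rangle=0$ and $\langle\bw,L\rangle\geq0$ for all submodules $L$. It is \emph{$\bw$-stable} if moreover $X\neq0$ and $\langle\bw,L\rangle>0$ for $L\neq0,X$.
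\end{definition}

Equivalently, $X$ is $\bw$-semistable if $\langle\bw,X\rangle=0=F_X[\bw]$.

\begin{theorem}[\cite{Kin94}]\label{thm:King}
Let $\bw\in\mathbb Z^n$ and $\bv\in\mathbb N^n$.
\begin{itemize}
\item[(i)] The $\bw$-semistable modules are closed under kernels, cokernels and extensions. The simple objects of this abelian category are the $\bw$-stable modules. In particular, these are bricks, and there are no non-zero maps between non-isomorphic ones.
\item[(ii)] Let $R_l$ be the space of semi-invariants on $\rep(A,\bv)$ for the character $\prod_i\det_i^{lw_i}$ of $\GL_\bv=\prod_i\GL_{v_i}$. Then $\Mss(\bv,\bw)=\operatorname{Proj}\bigoplus_{l\geq0}R_l$ is a projective variety and is a quotient of the open set of $\bw$-semistable modules. It contains, as an open subset, the geometric quotient $\Mst(\bv,\bw)$ of the open set of $\bw$-stable modules.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:edge}
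Let $\PP$ be the Newton polytope of a module, and suppose that $\langle\bg,-\rangle$ takes a positive value on $\PP$. Then there are a vertex $\bc\neq0$ of $\PP$ and a weight $\bw\in\mathbb Z^n$ with the following property. If $\PP(M)=\PP$, then the quotient $N$ of $M$ with dimension vector $\bc$ is $\bw$-semistable, and every $\bw$-stable quotient $B$ of $N$ satisfies $\langle\bg,B\rangle>0$.
\end{lemma}
\begin{proof}
The origin is a vertex of $\PP$ at which $\langle\bg,-\rangle$ is not maximal. So $\PP$ has an edge $[0,\bc]$ with $\langle\bg,\bc\rangle>0$. Choose $\bw\in\mathbb Z^n$ whose maximum on $\PP$ is attained exactly on this edge. This maximum is $0$, so $N$ is $\bw$-semistable, and $\dimv B$ is a non-zero point of the edge.
\end{proof}

\begin{lemma}\label{lem:image}
Let $M$ be a module with $F_M[\bw]=0$.
\begin{itemize}
\item[(i)] If every submodule $L$ of a module $Y$ satisfies $\langle\bw,L\rangle\geq0$, then the image of any map $M\to Y$ is $\bw$-semistable.
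\item[(ii)] Up to isomorphism, only finitely many $\bw$-stable modules $B$ satisfy $\Hom_A(M,B)\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is immediate from the definitions. For (ii), take non-zero maps from $M$ to pairwise non-isomorphic $\bw$-stable modules $B_1,\ldots,B_s$. By (i), the image of $M\to\bigoplus_iB_i$ is semistable, so it is the sum of some of the $B_i$. It projects non-trivially to each $B_i$, so the map is surjective and $s\leq\dim M$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\mathcal Z\subseteq\rep(A,\bv)$ be a $\GL_\bv$-invariant locally closed subset, and put $p=\dim\mathcal Z-\dim\GL_\bv+1$. The set of $d\in\PHom(\bg)$ such that $M_d$ has a quotient in $\mathcal Z$ is constructible of codimension at least $\langle\bg,\bv\rangle+1-p$.
\end{lemma}
\begin{proof}
Consider the variety of triples $(X,\varphi,d)$, where $X\in\mathcal Z$, the homomorphism $\varphi:P^0_\bg\to X$ is surjective, and $\varphi d=0$. For fixed $(X,\varphi)$, the maps $d$ form a subspace of codimension $\hom(P^1_\bg,X)$. So this variety has dimension at most
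\[\dim\mathcal Z+\hom(P^0_\bg,X)+\dim\PHom(\bg)-\hom(P^1_\bg,X)=\dim\mathcal Z+\dim\PHom(\bg)-\langle\bg,\bv\rangle.\]
The set in question is its image in $\PHom(\bg)$, and $\GL_\bv$ acts freely on the fibres.
\end{proof}

We use the lemma in two cases. If $\mathcal Z$ is the orbit of a brick, then $p=0$. If $\mathcal Z$ is the set of $\bw$-stable modules, then $p=\dim\Mst(\bv,\bw)$.

\section{Newton polytopes of general presentations}

\subsection{Divisibility of the vertices}
Let $\Gr_\bv(M)$ be the projective scheme of quotient modules of $M$ with dimension vector $\bv$. The set of $d\in\PHom(\bg)$ with $\Gr_\bv(M_d)\neq\emptyset$ is the projection of a closed subset of $\PHom(\bg)\times\Gr_\bv(P^0_\bg)$, so it is closed. Only finitely many $\bv$ occur. Let $U(\bg)$ be the complement of the union of those of these closed sets which are proper. It is a non-empty open subset of $\PHom(\bg)$.

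\begin{definition}[Newton polytope of a $g$-vector]
We put $\PP(\bg)=\PP(M_d)$, where $d$ is any element of $U(\bg)$.
\end{definition}

By construction, if $\bc$ is a vertex of $\PP(\bg)$, then $M_d$ has a quotient with dimension vector $\bc$ for \emph{every} $d\in\PHom(\bg)$. Applying this to direct sums, we get
\begin{equation}\label{eqn:subadd}
\PP((m+m')\bg)\subseteq\PP(m\bg)+\PP(m'\bg).
\end{equation}

The next lemma is a geometric form of Amitsur's theorem that generic $m\times m$ matrices generate a division algebra of degree $m$; see \cite{Ami72}.

\begin{lemma}\label{lem:div}
Let $V$ and $W$ be finite dimensional rational representations of $\GL_m$. Suppose that a scalar matrix $\lambda$ acts trivially on $V$ and acts on $W$ as $\lambda^\epsilon$, where $\epsilon\in\{1,-1\}$. If there is an equivariant morphism from a non-empty invariant open subset of $V$ to the Grassmannian of $t$-dimensional subspaces of $W$, then $m$ divides $t$.
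\end{lemma}
\begin{proof}
Compose the morphism with the Pl\"ucker embedding. Since $\kk[V]$ is factorial, the resulting rational map is given by a polynomial map $f:V\to\bigwedge^tW$ with coprime coordinates, and $f$ is unique up to a non-zero scalar. For $\gamma\in\GL_m$, the map $v\mapsto\gamma f(\gamma^{-1}v)$ has the same properties. So $f$ spans a one-dimensional subrepresentation of $\kk[V]\otimes\bigwedge^tW$, on which $\GL_m$ acts as $\det^j$ for some integer $j$. Evaluating at scalar matrices, we get $\epsilon t=jm$.
\end{proof}

We identify $P^0_{m\bg}=P^0_\bg\otimes\kk^m$ and $P^1_{m\bg}=P^1_\bg\otimes\kk^m$. Then $\GL_m$ acts on $\PHom(m\bg)$ by conjugation, the scalar matrices act trivially, and $U(m\bg)$ is invariant.

\begin{proposition}\label{pro:div}
Every vertex $\bc$ of $\PP(m\bg)$ lies in $m\mathbb Z^n$.
\end{proposition}
\begin{proof}
Put $U=U(m\bg)$. Let $\mathcal I\subseteq U\times\Gr_\bc(P^0_{m\bg})$ be the closed subscheme of pairs $(d,\varphi)$ with $\varphi d=0$. The projection $\mathcal I\to U$ is projective, and its fibre over $d$ is $\Gr_\bc(M_d)$. The tangent space of this fibre at $M_d/L$ is $\Hom_A(L,M_d/L)$; see \cite[Section 3]{Sch92}. By Lemma \ref{lem:vertex}, the fibre is a single reduced point. So the projection is a surjective closed immersion, and it is an isomorphism because $U$ is reduced.

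Hence the kernel $L_d\subseteq P^0_\bg\otimes\kk^m$ of $\varphi$ depends algebraically on $d\in U$. By uniqueness, it depends equivariantly on $d$. Lemma \ref{lem:div}, applied to $e_iL_d\subseteq e_iP^0_\bg\otimes\kk^m$, shows that $m$ divides $\dim e_iL_d=m\dim e_iP^0_\bg-c_i$.
\end{proof}

\subsection{Stabilization}

\begin{theorem}[Theorem \ref{B-thm}]\label{thm:stab}
The polytopes $\PP_m=\frac1m\PP(m\bg)$ have integer vertices. There is a polytope $\PP_\infty(\bg)$ which is contained in every $\PP_m$ and equals $\PP_m$ for all sufficiently large $m$.
\end{theorem}
\begin{proof}
The first statement is Proposition \ref{pro:div}. By \eqref{eqn:subadd}, we have $\PP_{mm'}\subseteq\PP_m\subseteq\PP_1$. There are only finitely many lattice polytopes in $\PP_1$, so we can choose $m_0$ such that $\PP_{m_0}$ is minimal under inclusion. Then $\PP_{m_0}=\PP_{mm_0}\subseteq\PP_m$ for every $m$. Write $m=am_0+b$ with $0\leq b<m_0$. By \eqref{eqn:subadd} again,
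\[\PP_m\subseteq\Big(1-\frac bm\Big)\PP_{m_0}+\frac bm\,\PP_1.\]
For large $m$, the right-hand side contains no lattice point outside $\PP_{m_0}$. As $\PP_m$ has integer vertices, we get $\PP_m=\PP_{m_0}$.
\end{proof}

\begin{example}
Let $A$ be given by the quiver with three arrows $x,y,z:1\to2$ and three arrows $x,y,z:2\to3$, with the commutativity relations. Take $\bg=(-1,2,0)$. For a general $d\in\PHom(m\bg)$, the module $M_d$ is the quotient of $P_1\otimes\kk^m$ by relations $x\otimes v=z\otimes Sv$ and $y\otimes v=z\otimes Tv$ for $v\in\kk^m$, where $S$ and $T$ are general matrices. So
\[\dimv M_d=(m,\,m,\,m-\rank(ST-TS)).\]
This is $(1,1,1)$ for $m=1$ and $(2,2,0)$ for $m=2$. Hence $\PP(\bg)\neq\PP_\infty(\bg)$.
\end{example}

\subsection{$F$-invariant and $E$-invariant of general presentations}

\begin{definition}[Partial $F$-invariant of two $g$-vectors]
For $\bg,\bh\in\mathbb Z^n$, we put
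\[F_\bg[\bh]=\max\{\langle\bh,\bv\rangle\mid\bv\in\PP_\infty(\bg)\}\in\mathbb Z_{\geq0}.\]
\end{definition}

The following result is due, in its asymptotic form, to Crawley-Boevey \cite{CB96} for quivers. Fei \cite[Theorem 3.6]{Fei23b} proved it for algebras and sufficiently divisible $l$; see also \cite{AI24}. We combine Crawley-Boevey's dimension count with Lemma \ref{lem:div}.

\begin{proposition}\label{pro:CB}
Let $X\in\mod A$, $\bh\in\mathbb Z^n$ and $l>(\dim X)^2$. Then $\ee(d,X)=lF_X[\bh]$ for a general $d\in\PHom(l\bh)$.
\end{proposition}
\begin{proof}
Put $V=\PHom(l\bh)$, and let $a$ be the minimum of $\hom(M_d,X)$ on $V$. The variety of pairs $(d,\varphi)\in V\times\Hom_A(P^0_{l\bh},X)$ with $\varphi d=0$ has dimension at least $\dim V+a$. Stratify it by the dimension vector of $L=\im\varphi$. The submodules of $X$ depend on at most $(\dim X)^2$ parameters, so the count in Lemma \ref{lem:count} bounds the dimension of a stratum by $(\dim X)^2+\dim V-l\langle\bh,L\rangle$. Together with \eqref{eqn:euler} and \eqref{eqn:lower}, this gives
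\[lF_X[\bh]\leq a+l\langle\bh,X\rangle\leq lF_X[\bh]+(\dim X)^2.\]
The middle term is the value of $\ee(d,X)$ for general $d$. Lemma \ref{lem:div}, applied to $\ker d_X\subseteq\Hom_A(P^0_\bh,X)\otimes D(\kk^l)$, shows that $l$ divides $a$. So the first inequality is an equality.
\end{proof}

\begin{theorem}[Theorem \ref{C-thm}]
For all sufficiently large $l$ and $m$, we have $\ee(l\bh,m\bg)=lm\,F_\bg[\bh]=lm\,F^{\rm op}_{-\bh}[-\bg]$.
\end{theorem}
\begin{proof}
By \eqref{eqn:lower} and Theorem \ref{thm:stab}, we have $\ee(l\bh,m\bg)\geq lm\,F_\bg[\bh]$ for all $l$ and $m$. Fix $m_0$ in the stable range of Theorem \ref{thm:stab}, and choose $d_j\in U((m_0+j)\bg)$ for $j=0,1$. By Proposition \ref{pro:CB}, for every large $l$ there is $d\in\PHom(l\bh)$ with $\ee(d,M_{d_j})=l(m_0+j)F_\bg[\bh]$ for both $j$. Every $m\geq m_0^2$ is a sum of copies of $m_0$ and $m_0+1$. The corresponding direct sum of copies of $d_0$ and $d_1$ gives the reverse inequality. The second formula follows from \eqref{eqn:dual}.
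\end{proof}

\section{Stable modules in the tame case}

\begin{lemma}\label{lem:T-to-st}
If $F_\bw[\bw]=0$, then $\dim\Mst(\bv,\bw)\leq1$ for every $\bv$.
\end{lemma}
\begin{proof}
Suppose that $\Mst(\bv,\bw)$ has an irreducible component of dimension at least $2$. Let $\mathcal Y$ be its closure in $\Mss(\bv,\bw)$, and put $\mathcal Y_0=\mathcal Y\setminus\Mst(\bv,\bw)$. Choose a point in each irreducible component of $\mathcal Y_0$, and let $X$ be the direct sum of semistable modules representing these points. By Theorem \ref{thm:stab} and Proposition \ref{pro:CB}, there are $l>0$ and $d\in\PHom(l\bw)$ with
\[F_{M_d}[\bw]=0\quad\text{and}\quad\ee(d,X)=0.\]

The function $B\mapsto\det d_B$ on $\rep(A,\bv)$ belongs to the space $R_l$ of Theorem \ref{thm:King}. Since $\mathcal Y$ is projective, its zero set in $\mathcal Y$ has an irreducible component $\mathcal Y'$ of dimension at least $\dim\mathcal Y-1\geq1$. If $\mathcal Y'$ were contained in $\mathcal Y_0$, it would be a component of $\mathcal Y_0$. This is impossible, because the function does not vanish at the chosen points. So infinitely many non-isomorphic $\bw$-stable modules $B$ satisfy $\det d_B=0$, that is, $\Hom_A(M_d,B)\neq0$. This contradicts Lemma \ref{lem:image} (ii).
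\end{proof}

\begin{lemma}\label{lem:st-to-T}
If $A$ is stably tame, then $F_{M_d}[\bg]=0$ for all $\bg\in\mathbb Z^n$ and $d\in U(\bg)$.
\end{lemma}
\begin{proof}
Otherwise, apply Lemma \ref{lem:edge} to $\PP(\bg)$. We get a weight $\bw$ such that, for every $d\in U(\bg)$, the module $M_d$ has a $\bw$-stable quotient whose dimension vector $\bv$ satisfies $\langle\bg,\bv\rangle\geq1$. There are finitely many such $\bv$. By Lemma \ref{lem:count}, each of them occurs on a set of codimension at least $1$. These sets cannot cover $U(\bg)$.
\end{proof}

\begin{theorem}\label{thm:tame}
The following statements are equivalent.
\begin{itemize}
\item[(i)] The algebra $A$ is $E$-tame.
\item[(ii)] We have $F_\bg[\bg]=0$ for all $\bg\in\mathbb Z^n$.
\item[(iii)] The algebra $A$ is stably tame.
\end{itemize}
\end{theorem}
\begin{proof}
We have $\ee(\bg,\bg)\geq F_\bg[\bg]\geq0$, so (i) implies (ii). By Lemma \ref{lem:T-to-st}, (ii) implies (iii).

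Assume (iii), and let $\bg\in\mathbb Z^n$. The duality $D$ sends $\bw$-stable modules to $(-\bw)$-stable modules, so $A^{\rm op}$ is stably tame as well. By Lemma \ref{lem:st-to-T} for $A^{\rm op}$, we can fix $d\in\PHom(\bg)$ with $F_{DK_d}[-\bg]=0$. This means that $\langle\bg,L\rangle\geq0$ for every submodule $L$ of $K_d$. By Lemma \ref{lem:image} (i), the sum of all $\bg$-semistable submodules of $K_d$ is $\bg$-semistable. Let $B_1,\ldots,B_s$ be its stable composition factors.

Since $\langle\bg,B_j\rangle=0$, Lemma \ref{lem:count} gives $d'\in U(\bg)$ such that no $B_j$ is a quotient of $M_{d'}$. By Lemma \ref{lem:st-to-T} and Lemma \ref{lem:image} (i), the image of any map $M_{d'}\to K_d$ is $\bg$-semistable. If it were non-zero, it would have some $B_j$ as a quotient. Hence $\Hom_A(M_{d'},K_d)=0$, and $\ee(\bg,\bg)=0$ by \eqref{eqn:AR}.
\end{proof}

\section{Stable modules in the wild case}

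\subsection{Extensions by a family of stable modules}\label{sec:family}
In this subsection and the next, we assume that $A$ is not $E$-tame. By Theorem \ref{thm:tame}, there is $\bg$ with $F_\bg[\bg]>0$. By Theorem \ref{thm:stab}, after replacing $\bg$ by a large multiple, we may assume that
\[\PP(2\bg)=2\PP(\bg)\]
and that $\langle\bg,-\rangle$ takes a positive value on $\PP(\bg)$. We fix $\bc$ and $\bw$ as in Lemma \ref{lem:edge} for this polytope. Stability refers to $\bw$ unless another weight is named. For $d\in U(\bg)$, let $N_d$ be the quotient of $M_d$ with dimension vector $\bc$. It is non-zero and semistable.

\begin{lemma}\label{lem:ext}
Let $d,d'\in U(\bg)$, and let $C$ be a stable quotient of $N_{d'}$. Then $\Ext^1_A(N_d,C)\neq0$.
\end{lemma}
\begin{proof}
Let $\pi:P^0_\bg\to N_{d'}\to C$ be the projection. Since $\langle\bg,C\rangle>0$, the map $d_C$ is not surjective. As $P^1_\bg$ is projective, there is $\xi:P^1_\bg\to P^0_\bg$ with $\pi\xi\notin\im d_C$. Consider
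\[\tilde d=\begin{pmatrix}d'&\xi\\0&d\end{pmatrix}\in\PHom(2\bg).\]
The vector $2\bc$ is a vertex of $\PP(2\bg)$, so $M_{\tilde d}$ has a quotient $Y$ with dimension vector $2\bc$. It is given by a surjection $(\alpha,\beta):P^0_\bg\oplus P^0_\bg\to Y$ with
\[\alpha d'=0\quad\text{and}\quad\alpha\xi+\beta d=0.\]
Thus $Y'=\im\alpha$ is a quotient of $M_{d'}$ and $Y/Y'$ is a quotient of $M_d$. Their dimension vectors lie in $\PP(\bg)$ and add up to $2\bc$, so both equal $\bc$. By Lemma \ref{lem:vertex}, we have $Y/Y'\cong N_d$, and $\pi=\rho\alpha$ for some $\rho:Y'\to C$.

If $\Ext^1_A(N_d,C)=0$, then $\rho$ extends to a map $\tilde\rho:Y\to C$. Then $\pi\xi=\tilde\rho\alpha\xi=-\tilde\rho\beta d$ lies in $\im d_C$, a contradiction.
\end{proof}

\begin{proposition}\label{pro:family}
There are presentations $d_1,d_2,\ldots\in U(\bg)$, a vector $\bv$ and an irreducible locally closed set $\mathcal F\subseteq\rep(A,\bv)$ of stable modules with the following properties.
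\begin{itemize}
\item[(i)] For $i\neq j$, the modules $N_{d_i}$ and $N_{d_j}$ have no common stable quotient.
\item[(ii)] Every non-empty open subset of $\mathcal F$ contains infinitely many isomorphism classes.
\item[(iii)] We have $\Ext^1_A(N_{d_i},C)\neq0$ for all $i$ and all $C\in\mathcal F$.
\end{itemize}
\end{proposition}
\begin{proof}
Each $N_d$ has finitely many stable quotients $B$ up to isomorphism, and they satisfy $\langle\bg,B\rangle>0$. So Lemma \ref{lem:count} allows us to choose the $d_i$ one after another such that (i) holds. Choose a stable quotient $B_i$ of each $N_{d_i}$. These are pairwise non-isomorphic, and infinitely many of them have the same dimension vector $\bv$. Regard those as points of $\rep(A,\bv)$, take their closure in the stable locus, and let $\mathcal F$ be an irreducible component of positive dimension. The $B_i$ lying in $\mathcal F$ are dense in it, which gives (ii). Part (iii) follows from Lemma \ref{lem:ext} by semicontinuity.
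\end{proof}

\subsection{A pair of orthogonal bricks}
For $X\in\mod A$, put
\[\partial X=-\langle\bw,X\rangle,\qquad a(X)=\min_{C\in\mathcal F}\hom(C,X),\qquad b(X)=\min_{C\in\mathcal F}\ext^1(X,C).\]
Both minima are attained on non-empty open subsets of $\mathcal F$. Since $\mathcal F$ is irreducible, every submodule $L\subseteq X$ satisfies
\begin{equation}\label{eqn:b}
b(X)\leq b(L)+b(X/L).
\end{equation}
In particular, $b(X)\leq\kappa\dim X$, where $\kappa$ is the maximum of $b$ on the simple modules.

Let $\mathcal T$ be the class of modules all of whose non-zero quotients $Q$ satisfy $\partial Q>0$. It is closed under quotients and finite direct sums. Note that $\partial\geq0$ on the quotients of a semistable module and $\partial\leq0$ on its submodules.

\begin{lemma}\label{lem:unbounded}
There is a sequence of modules in $\mathcal T$ on which $\partial$ is bounded and $b$ is unbounded.
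\end{lemma}
\begin{proof}
Let $Y_m=N_{d_1}\oplus\cdots\oplus N_{d_m}$, and let $L_m$ be the image of the map $P^0_\bg\to Y_m$ whose components are the projections. Put $X_m=Y_m/L_m$. Since $\dim L_m\leq\dim P^0_\bg$, the integers $\partial X_m=-\partial L_m$ are bounded. By Proposition \ref{pro:family} (iii) and \eqref{eqn:b}, we have $b(X_m)\geq m-\kappa\dim P^0_\bg$.

Suppose that $X_m\notin\mathcal T$. As $Y_m$ is semistable, $X_m$ then has a non-zero semistable quotient, and hence a stable quotient $B$. By Proposition \ref{pro:family} (i), the map $Y_m\to B$ is non-zero on exactly one summand $N_{d_i}$. But it vanishes on $L_m$, which projects onto $N_{d_i}$. This is a contradiction.
\end{proof}

Let $\delta\geq1$ be the least integer such that $b$ is unbounded on $\{X\in\mathcal T\mid\partial X\leq\delta\}$. Let $b_0$ be the maximum of $b$ on $\{X\in\mathcal T\mid\partial X<\delta\}$.

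\begin{definition}[Extremal module]
A module $X$ is \emph{extremal} if $X\in\mathcal T$, $\partial X=\delta$ and
\[b(X)>\max\{2b_0,\ \kappa(v_1+\cdots+v_n),\ 3\}.\]
\end{definition}

Extremal modules exist by the choice of $\delta$.

\begin{lemma}\label{lem:extremal}
Let $X$ be an extremal module.
\begin{itemize}
\item[(i)] Every submodule $L\neq X$ satisfies $\partial L\leq0$. In particular, $X$ is stable for the weight $(\dim X)\bw+\delta(1,\ldots,1)$.
\item[(ii)] If $0\to C\to Y\to X\to0$ is a non-split exact sequence with $C\in\mathcal F$, then $Y$ is extremal.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Otherwise, let $L\neq X$ be a minimal submodule with $\partial L>0$. Then $L$ and $X/L$ are non-zero modules in $\mathcal T$, and $\partial L+\partial(X/L)=\delta$. So both values are less than $\delta$, and \eqref{eqn:b} gives $b(X)\leq2b_0$, a contradiction. The stated weight takes the value $\delta\dim L-(\dim X)\partial L$ on $L$. This is zero for $L=X$ and positive for $L\neq0,X$.

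(ii) Let $Q$ be a non-zero quotient of $Y$, and let $Q'\subseteq Q$ be the image of $C$. Both $\partial Q'$ and $\partial(Q/Q')$ are non-negative. If both vanish, then $Q=Q'$ because $X\in\mathcal T$, and $C\to Q$ is an isomorphism because $C$ is stable. This would split the sequence. So $Y\in\mathcal T$, and clearly $\partial Y=\delta$. Choose $C'\in\mathcal F$ with $C'\not\cong C$ and $\ext^1(Y,C')=b(Y)$. Since $\Hom_A(C,C')=0$, the map $\Ext^1_A(X,C')\to\Ext^1_A(Y,C')$ is injective. Hence $b(Y)\geq b(X)$.
\end{proof}

\begin{lemma}\label{lem:a=0}
There is an extremal module $X$ with $a(X)=0$.
\end{lemma}
\begin{proof}
Choose an extremal module $X$ with $a(X)$ minimal, and suppose that $a(X)>0$. By Proposition \ref{pro:family} (ii), there are pairwise non-isomorphic $C_1,C_2,\ldots\in\mathcal F$ with $\hom(C_i,X)=a(X)$. Choose non-zero maps $f_i:C_i\to X$, and put $L_j=\sum_{i\leq j}\im f_i$.

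Suppose that $L_j\neq X$. Then $\partial L_j\leq0$ by Lemma \ref{lem:extremal} (i), so $L_j$ is a semistable quotient of $C_1\oplus\cdots\oplus C_j$. The kernel is a sum of some of the $C_i$, and no $f_i$ is zero. Hence $L_j\cong C_1\oplus\cdots\oplus C_j$. For dimension reasons, there is therefore a first index $j$ with $L_j=X$.

Now $X/L_{j-1}$ is a quotient of $C_j$, so $b(X/L_{j-1})\leq\kappa(v_1+\cdots+v_n)<b(X)$. Choose $C\in\mathcal F$, not isomorphic to any of $C_1,\ldots,C_{j-1}$, with $\ext^1(X/L_{j-1},C)<\ext^1(X,C)$. Then some class $\zeta\in\Ext^1_A(X,C)$ has non-zero restriction to $L_{j-1}$. So its pullback along $f_i$ is non-zero for some $i<j$. Let $0\to C\to Y\to X\to0$ represent $\zeta$. Since $\Hom_A(C_i,C)=0$, we have
\[\Hom_A(C_i,Y)\cong\ker\big(\Hom_A(C_i,X)\to\Ext^1_A(C_i,C)\big),\]
and this kernel does not contain $f_i$. Hence $a(Y)<a(X)$. As $Y$ is extremal by Lemma \ref{lem:extremal} (ii), this contradicts the choice of $X$.
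\end{proof}

\begin{proposition}\label{pro:pair}
There are a brick $X\in\mathcal T$, a $\bw$-stable module $C$ and a weight $\bu\in\mathbb Z^n$ such that
\[\Hom_A(X,C)=0=\Hom_A(C,X),\qquad\ext^1(X,C)\geq4,\]
and the middle term of every non-split exact sequence $0\to C\to Y\to X\to0$ is $\bu$-stable.
\end{proposition}
\begin{proof}
Take $X$ as in Lemma \ref{lem:a=0}, and take $C\in\mathcal F$ with $\hom(C,X)=0$. Then $\ext^1(X,C)\geq b(X)\geq4$. The image of a non-zero map $X\to C$ would satisfy both $\partial>0$ and $\partial\leq0$, so there is no such map. The remaining statements follow from Lemma \ref{lem:extremal}, with $\bu=(\dim X+\dim C)\bw+\delta(1,\ldots,1)$.
\end{proof}

\subsection{Rank inequalities near a stable module}
Here $A$ is arbitrary. For a presentation $\sigma$, let $\sigma^\perp$ be the class of modules $Y$ such that $\sigma_Y$ is bijective.

\begin{lemma}\label{lem:perp}
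Suppose that $\bg_\sigma$ is a positive multiple of $\bu$, and let $Y\in\sigma^\perp$. Then $Y$ is $\bu$-semistable. If $L$ is a submodule with $\langle\bu,L\rangle=0$, then $L$ and $Y/L$ belong to $\sigma^\perp$.
\end{lemma}
\begin{proof}
For every submodule $L$, the map $\sigma_L$ is injective. By \eqref{eqn:euler}, we get $\langle\bu,L\rangle\geq0$, with equality exactly when $\sigma_L$ is bijective. In that case $\sigma_{Y/L}$ is bijective as well.
\end{proof}

The block matrices in the next proof are those of Cramer's rule for universal localizations \cite{Coh06,Sch85}.

\begin{lemma}\label{lem:rank}
Let $Y_0$ be a $\bu$-stable module of dimension $t$, and let $\Phi$ be a finite set of presentations. There is a presentation $\sigma$, with $\bg_\sigma$ a positive multiple of $\bu$ and $Y_0\in\sigma^\perp$, such that
\[\rank\varphi_Y\geq\frac{\dim Y}{t}\,\rank\varphi_{Y_0}\qquad\text{for all }\varphi\in\Phi\text{ and }Y\in\sigma^\perp.\]
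\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of presentations $\sigma$ with $\bg_\sigma\in\mathbb Z_{\geq0}\bu$ and $Y_0\in\sigma^\perp$. By Proposition \ref{pro:CB}, it contains an element $\sigma_0$ whose $g$-vector is a positive multiple of $\bu$.

Call an operator $\Hom_A(P,Y)\to\Hom_A(Q,Y)$ \emph{rational} if it is given by a formula $\alpha_Y+\beta_Y\sigma_Y^{-1}\gamma_Y$, where $\sigma\in\Sigma$ and $\alpha,\beta,\gamma$ are maps between projective modules. It is defined for $Y\in\sigma^\perp$, and we call $\sigma$ its denominator. We omit the index $Y$ in the formulas below. Sums and matrices of rational operators are rational, by taking direct sums of denominators. So are composites, since
\[(\alpha+\beta\sigma^{-1}\gamma)(\alpha'+\beta'\sigma'^{-1}\gamma')=\alpha\alpha'+\begin{pmatrix}\beta&\alpha\beta'\end{pmatrix}\begin{pmatrix}\sigma&-\gamma\beta'\\0&\sigma'\end{pmatrix}^{-1}\begin{pmatrix}\gamma\alpha'\\ \gamma'\end{pmatrix}.\]

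Hence the rational operators on $Y_0=\Hom_A(A,Y_0)$ form a subalgebra $\mathcal R\subseteq\End_\kk(Y_0)$, which contains the action of $A$. Projective modules are summands of free modules, so $\mathcal R$ also contains the matrix entries of $(\sigma_0)_{Y_0}^{-1}$. An $\mathcal R$-invariant subspace $L$ is therefore a submodule on which $\sigma_0$ is bijective. Then $\langle\bu,L\rangle=0$, and $L$ is $0$ or $Y_0$ by stability. By Burnside's theorem, $\mathcal R=\End_\kk(Y_0)$. It follows that every linear map $\Hom_A(P,Y_0)\to\Hom_A(Q,Y_0)$ is the value of a rational operator.

Let $\varphi\in\Phi$ and $r=\rank\varphi_{Y_0}$. The map $\varphi_{Y_0}^{\oplus t}$ has rank $rt=\dim Y_0^r$. So there are rational operators $\lambda$ and $\mu$ such that $\lambda\,\varphi^{\oplus t}\mu:Y^r\to Y^r$ is the identity for $Y=Y_0$. Write this composite as $\alpha+\beta\sigma_1^{-1}\gamma$. Wherever it is defined, it is bijective if and only if
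\[\sigma_2=\begin{pmatrix}\sigma_1&-\gamma\\ \beta&\alpha\end{pmatrix}\]
is bijective. The presentation $\sigma_2$ has the same $g$-vector as $\sigma_1$, so it belongs to $\Sigma$. If $\sigma_1$, $\sigma_2$ and the denominators of $\lambda$ and $\mu$ are bijective on $Y$, then $t\rank\varphi_Y\geq r\dim Y$. We take for $\sigma$ the direct sum of $\sigma_0$ and of all these presentations, for all $\varphi\in\Phi$.
\end{proof}

\subsection{The embedding}
Assume again that $A$ is not $E$-tame, and keep $X$, $C$ and $\bu$ from Proposition \ref{pro:pair}. Choose four linearly independent classes in $\Ext^1_A(X,C)$. Represent them by derivations $\zeta_0,\ldots,\zeta_3:A\to\Hom_\kk(X,C)$ which vanish on the idempotents $e_i$. Put $\Lambda=\kk\langle x_1,x_2,x_3\rangle$. For $Z\in\mod\Lambda$, let $G(Z)$ be the space $(C\otimes Z)\oplus(X\otimes Z)$, on which $f\in A$ acts as
\[\begin{pmatrix}f\otimes1&\zeta_0(f)\otimes1+\sum_{i=1}^3\zeta_i(f)\otimes x_i\\0&f\otimes1\end{pmatrix}.\]
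This defines an exact functor $G:\mod\Lambda\to\mod A$.

The functor $G$ is fully faithful, by the standard argument for orthogonal bricks \cite{Rin76}. Indeed, a map $G(Z)\to G(Z')$ sends $C\otimes Z$ to $C\otimes Z'$, and it induces maps $1\otimes h$ on this submodule and $1\otimes h'$ on the quotient. Comparing the extension classes in $\Ext^1_A(X,C)\otimes\Hom_\kk(Z,Z')$, we get $h=h'$ and $hx_i=x_ih'$. The map then equals $G(h)$, because $\Hom_A(X,C)=0$. Orthogonality also gives
\begin{equation}\label{eqn:recover}
\Hom_A(C,G(Z))=Z\quad\text{and}\quad\Hom_A(G(Z),X)=DZ.
\end{equation}

Let $Y_0$ be the image under $G$ of the one-dimensional module on which all $x_i$ act as zero. It is $\bu$-stable by Proposition \ref{pro:pair}.

\begin{proposition}\label{pro:local}
There is a presentation $\sigma$ with $Y_0\in\sigma^\perp$ and with the following property. If $G(Z)\in\sigma^\perp$, then $G(Z)$ is $\bu$-semistable, and every submodule $L\subseteq G(Z)$ with $\langle\bu,L\rangle=0$ is of the form $G(Z')$ for a submodule $Z'\subseteq Z$.
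\end{proposition}
\begin{proof}
Choose presentations $\varphi$ and $\psi$ with $M_\varphi\cong C$ and $K_\psi\cong X$. Apply Lemma \ref{lem:rank} to $Y_0$ and to the set consisting of $\varphi$, $\psi$ and the identity maps of $P_1,\ldots,P_n$. Let $Y\in\sigma^\perp$, and put $l=\dim Y/\dim Y_0$. The identity maps give $\dim e_iY\geq l\dim e_iY_0$ for all $i$, and summing over $i$ shows that these are equalities. The inequalities for $\varphi$ and $\psi$ then bound $\ker\varphi_Y$ and the cokernel of $\psi_Y$. By \eqref{eqn:AR} and \eqref{eqn:recover}, we obtain
\begin{equation}\label{eqn:three}
\dimv Y=l\dimv Y_0,\qquad\hom(C,Y)\leq l,\qquad\hom(Y,X)\leq l.
\end{equation}

Now let $G(Z)\in\sigma^\perp$, and let $L$ be a submodule with $\langle\bu,L\rangle=0$. By Lemma \ref{lem:perp}, $G(Z)$ is $\bu$-semistable, and \eqref{eqn:three} applies to $L$ and to $G(Z)/L$, with numbers $l'$ and $l''$ such that $l'+l''=\dim Z$. By \eqref{eqn:recover} and the left exactness of $\Hom$, all four inequalities are equalities. So the subspace $Z_2=\Hom_A(C,L)$ of $Z$ has dimension $l'$, and so does the annihilator $Z_1\subseteq Z$ of $\Hom_A(G(Z)/L,X)\subseteq DZ$.

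Let $H=L\cap(C\otimes Z)$, and let $I$ be the image of $L$ in $X\otimes Z$. By construction, $C\otimes Z_2\subseteq H$ and $I\subseteq X\otimes Z_1$. Since $C\otimes Z$ is $\bw$-semistable, we have $\partial H\leq0$. Hence
\[\partial I\geq\partial L=l'\,\partial Y_0=\partial(X\otimes Z_1).\]
As $X\otimes Z_1\in\mathcal T$, this forces $I=X\otimes Z_1$. Comparing dimensions, we get $H=C\otimes Z_2$.

It follows that the extension class of $G(Z)$ has zero image in $\Ext^1_A(X\otimes Z_1,C\otimes Z/Z_2)$. The classes of the $\zeta_i$ are linearly independent, so $Z_1\subseteq Z_2$ and $x_iZ_1\subseteq Z_2$ for all $i$. Thus $Z'=Z_1=Z_2$ is a submodule of $Z$. The map $L\to G(Z/Z')$ factors through a map $X\otimes Z'\to C\otimes Z/Z'$, so it is zero. Hence $L\subseteq G(Z')$, and the two modules have the same dimension.
\end{proof}

The action of $A$ on $G(Z)$ is affine-linear in the $x_i$, and the idempotents act independently of the $x_i$. So there are square matrices $S_0,\ldots,S_3$ over $\kk$ such that
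\begin{equation}\label{eqn:pencil}
\sigma_{G(Z)}=S_0\otimes1+S_1\otimes x_1+S_2\otimes x_2+S_3\otimes x_3
\end{equation}
for all $Z$. The matrix $S_0=\sigma_{Y_0}$ is invertible.

\begin{lemma}\label{lem:subst}
There are an integer $N$ and a surjective homomorphism $\Lambda\to\Mat_N(\kk\langle x,y\rangle)$ under which the pencil \eqref{eqn:pencil} becomes invertible.
\end{lemma}
\begin{proof}
Let $p$ be the size of the matrices $S_i$, and put $N=p^2+2$. Choose $u_1,u_2\in\Mat_N(\kk)$ which generate $\Mat_N(\kk)$ and make
\[T=S_0\otimes1+S_1\otimes u_1+S_2\otimes u_2\]
invertible. This is possible, since each condition holds on a non-empty open set of pairs. Fix a non-zero row vector $\eta$ of length $N$. The condition
\[(1\otimes\eta)\,T^{-1}(S_3\otimes\xi)=0\]
consists of $p^2$ linear equations on a column vector $\xi$. So it has linearly independent solutions $\xi_1$ and $\xi_2$. We send
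\[x_1\mapsto u_1,\qquad x_2\mapsto u_2,\qquad x_3\mapsto\xi_1\eta\,x+\xi_2\eta\,y.\]
The image contains $\Mat_N(\kk)$. Since $\xi_1\eta$ and $\xi_2\eta$ are linearly independent, it also contains $x$ and $y$. So the homomorphism is surjective.

Put $T_j=T^{-1}(S_3\otimes\xi_j)(1\otimes\eta)$. Then $T_iT_j=0$ for all $i,j\in\{1,2\}$. The pencil becomes $T(1+T_1x+T_2y)$, which has the inverse $(1-T_1x-T_2y)T^{-1}$.
\end{proof}

\begin{theorem}\label{thm:wild}
If $A$ is not $E$-tame, then $A$ is stably wild.
\end{theorem}
\begin{proof}
For $Z\in\mod\kk\langle x,y\rangle$, regard $\kk^N\otimes Z$ as a $\Lambda$-module through the homomorphism of Lemma \ref{lem:subst}. Since this homomorphism is surjective, the functor $Z\mapsto\kk^N\otimes Z$ is fully faithful and preserves simple modules. So the functor $Z\mapsto G(\kk^N\otimes Z)$ is fully faithful. It is given by the bimodule
\[W=(C\oplus X)\otimes\kk^N\otimes\kk\langle x,y\rangle,\]
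which is free of finite rank over $\kk\langle x,y\rangle$. By Lemma \ref{lem:subst}, all its values lie in $\sigma^\perp$. By Proposition \ref{pro:local}, it sends simple modules to $\bu$-stable modules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A-thm}]
If $A$ is $E$-tame, then it is stably tame by Theorem \ref{thm:tame}. Otherwise it is stably wild by Theorem \ref{thm:wild}. It remains to bound the dimensions of the moduli spaces of a stably wild algebra. Let $W$ and $\bu$ be as in Definition \ref{def:main}. Each $e_iW$ is projective, and hence free, over $\kk\langle x,y\rangle$ \cite{Coh06}. Let $v_i$ be its rank. The simple $\kk\langle x,y\rangle$-modules of dimension $l$ form a non-empty open subset of $\Mat_l(\kk)^2$. The functor $W\otimes-$ gives a morphism from this set to $\Mst(l\bv,\bu)$, whose non-empty fibres are orbits of dimension $l^2-1$. So $\dim\Mst(l\bv,\bu)\geq l^2+1$. In particular, no algebra is both stably tame and stably wild.
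\end{proof}

\subsection{Comparison with bricks}\label{sec:bricks}
Fix $q\in\kk\setminus\{0,1\}$. Start from the Kronecker quiver with arrows $a,b:1\to2$, and add loops $s_1,\ldots,s_r$ at the vertex $1$ and loops $t_1,\ldots,t_r$ at the vertex $2$. Let $A_r$ be the algebra given by this quiver and the relations
\[s_is_j=t_it_j=0,\qquad t_ia=as_i,\qquad t_ib=q\,bs_i\qquad(1\leq i,j\leq r).\]

\begin{proposition}
\begin{itemize}
\item[(i)] Every $A_r$ is $E$-tame.
\item[(ii)] The algebra $A_3$ is strictly wild.
\item[(iii)] The algebra $A_2$ has a two-parameter family of bricks and is not strictly wild.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Put $z_i=s_i+t_i$. On any module $Y$, the kernel and the image of $z_i$ are submodules, and $\dimv z_iY=\dimv Y/\ker z_i$. Since $z_i$ is nilpotent, it follows that $z_iY=0$ if $Y$ is stable. So the stable modules are those of the Kronecker quiver, and Theorem \ref{thm:tame} applies.

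(ii) Let $R_\lambda$ be the Kronecker module with dimension vector $(1,1)$, $a=1$ and $b=\lambda$. For $\lambda\neq0$, the bricks $R_\lambda$ and $R_{\lambda/q}$ are $\Hom$-orthogonal. Letting $z_1,\ldots,z_r$ act from the first to the second by arbitrary scalars, we get $r$ linearly independent extension classes. So the representations of the $r$-arrow Kronecker quiver embed fully faithfully and exactly into $\mod A_r$. For $r=3$ this quiver is strictly wild.

(iii) For $r=2$, the construction in (ii) gives a two-parameter family of bricks with dimension vector $(2,2)$. A strictly wild algebra has families of bricks with arbitrarily many parameters. So it suffices to show that the bricks of $A_2$ depend on at most two parameters.

Let $Y$ be a non-simple brick. The simple module at $2$ is not a quotient of $Y$, since it would also be a submodule. Dually, the simple module at $1$ is not a submodule. The maps $z_i$ preserve the Harder--Narasimhan filtration of the underlying Kronecker module for the slope $\dim e_1Y/\dim Y$, and they act nilpotently on its factors. So $Y$ has a submodule $B'$ and a quotient $B''$ which are stable Kronecker modules, of the largest and the smallest slope in this filtration. If the two slopes differ, then the Euler form of the Kronecker quiver gives $\Hom(B'',B')\neq0$, which is impossible for a brick $Y$. If they agree and are not $1/2$, then $B'\cong B''$, and so $Y=B'$.

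In the remaining case $Y$ is regular as a Kronecker module, and $z_i$ sends its summand with parameter $\lambda\in\mathbb P^1$ to its summand with parameter $\lambda/q$. So all parameters lie in one orbit of multiplication by $q$. If this orbit is $\{0\}$ or $\{\infty\}$, then again $Y=B'$. Otherwise we may identify $e_1Y$ with $e_2Y$ through $a$. The unipotent part of $b$ is then an automorphism of $Y$, and so it is the identity. Thus $Y$ is a representation of the quiver with two arrows $\lambda\to\lambda/q$ for each $\lambda$ in the orbit, on which all paths of length two vanish. The separated quiver is a disjoint union of Kronecker quivers. Hence $Y$ is determined by one value of $\lambda$ and one Kronecker brick.
\end{proof}

\end{document}
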